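\documentclass{amsart}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\SSp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\title{On closed ancient mean curvature flows with prescribed blow-downs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be an embedded self-shrinker that is closed or asymptotically conical. We prove that $S\times\RR^k$ is the blow-down of a smooth, closed, embedded ancient mean curvature flow if and only if $S$ is closed. The new flows exist for every non-round closed $S$ and every $k\geq1$. Their diameter is of order $|t|^{\mu/2}$, where $\mu>1$ is the top eigenvalue of the stability operator of $S$, and at this scale they converge to a $k$-dimensional ellipsoid that can be prescribed. Consequently, in $\RR^4$ and in all higher dimensions, there are closed embedded ancient flows of entropy less than $3$ whose diameter and curvature exceed any given power of $|t|$.
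\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sec_Intro}

A family of hypersurfaces $\{M_t\}$ in $\RR^{N+1}$ moving by mean curvature is an \textbf{ancient flow} if it is defined for all $t\in(-\infty,t_0]$. We call the flow \textbf{closed} if every $M_t$ is compact without boundary. We say that it has \textbf{blow-down} $\Sigma$ if
\[
|t|^{-1/2}M_t\longrightarrow\Sigma\qquad\text{as }t\to-\infty,
\]
smoothly on compact sets and with multiplicity one. In this case $\Sigma$ is a \textbf{self-shrinker}, that is, it satisfies $\vec H=-X^\perp/2$.

The blow-down of a closed flow need not be closed. The basic examples are the \textbf{ancient ovals} of White \cite{Whi03} and Haslhofer--Hershkovits \cite{HH16}, see also \cite{Wan11}. They are convex, and their blow-downs are the round cylinders $\SSp^n_{\sqrt{2n}}\times\RR^k$. Their asymptotics and moduli are by now well understood \cite{ADS19,DH21,BL25}. The other closed embedded ancient flows that we know from the literature either emerge from a closed self-shrinker \cite{BLM21,ChM22,CCMS24}, or collapse to a hyperplane with multiplicity \cite{Wan11,BLT21,MY25}. Ancient flows with blow-down $S\times\RR$, for an arbitrary closed embedded self-shrinker $S$, were constructed by Sun--Wang \cite{SW23}. These are translators, so they are never closed.

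This raises the question of which noncompact self-shrinkers are blow-downs of closed ancient flows, and in particular whether any of them is different from a round cylinder. The corresponding question forward in time was recently answered by Chen--Lee--Sun--Zhao \cite{CLSZ26}, following Lee--Zhao \cite{LZ24}. They consider products $S\times\RR^k$ with $S$ closed or asymptotically conical, and show that every nonflat one models a singularity of a closed embedded flow. We answer the backward question for the same class of self-shrinkers.

\begin{Thm}\label{Thm_Main}
Let $S\subset\RR^{n+1}$ be a smooth, connected, properly embedded self-shrinker that is closed or asymptotically conical, and let $k\geq0$. Then $S\times\RR^k$ is the blow-down of a smooth closed embedded ancient mean curvature flow if and only if $S$ is closed.
\end{Thm}

The necessity is an easy comparison with spheres. The content of the theorem is the existence when $S$ is closed and not round. There is no restriction on the dimension, topology, symmetry or entropy of $S$.

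\subsection{Ancient ovals over a self-shrinker}
Let $S$ be closed, and let $\Omega$ be the bounded region that it encloses. Let $\mu$ be the largest eigenvalue of the stability operator
\[
L:=\Delta_S-\tfrac12\langle x,\nabla_S\,\cdot\,\rangle+|A_S|^2+\tfrac12,
\]
and fix a positive eigenfunction $\psi$. One has $\mu>1$ unless $S$ is a round sphere.

\begin{Thm}[cf.\ Theorem \ref{Thm_Existence}]\label{Thm_Intro_Ovals}
Let $S\subset\RR^{n+1}$ be a closed, connected, embedded self-shrinker that is not a round sphere. Let $k\geq1$ and $Q(y)=\sum_{i=1}^ka_iy_i^2$ with all $a_i>0$. Then there is a smooth closed embedded ancient flow $\{M_t\}$ in $\RR^{n+1}\times\RR^k$ with the following properties.
\begin{enumerate}[(i)]
\item $M_t$ is diffeomorphic to the boundary of $\overline\Omega\times\overline{B^k}$, with corners rounded.
\item The blow-down is $S\times\RR^k$. On bounded sets, $|t|^{-1/2}M_t$ is the normal graph over $S\times\RR^k$ of
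\[
-|t|^{1-\mu}\Big(Q(y)-2\sum_{i}a_i\Big)\psi+O\big(|t|^{3(1-\mu)/2}\big).
\]
\item The entropy of $M_t$ is at most the entropy of $S$.
\end{enumerate}
\end{Thm}

For example, the torus of Angenent \cite{Ang92} gives ancient flows of hypersurfaces diffeomorphic to $\SSp^1\times\SSp^{k+1}$.

The round ovals are driven by a neutral eigenfunction of the cylinder. The eigenfunction in (ii) is unstable, precisely because $\mu>1$, and this makes a direct construction possible. We first build an approximate solution of very high order near $S\times\RR^k$. We then close it up at time $t_j\to-\infty$ and run the flow. Two things have to be shown.

First, the flow must stay close to the approximate solution, although $S\times\RR^k$ has many unstable directions. We use a barrier that decays backward in time faster than every eigenmode. Prescribing an asymptotic region and trapping the approximating solutions with a rapidly decaying barrier is a technique used by Chan \cite{Cha97} for minimizing hypersurfaces and by Sun--Wang \cite{SW23} for translators.

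Second, the flow must stay smooth. Far from the center, its $(n+1)$-dimensional cross-sections follow a flow that leaves $S$ inward and disappears, and that flow becomes singular. The full hypersurface remains smooth because it is locally a graph in one of the $\RR^k$-directions, so the estimates of Ecker--Huisken \cite{EH91} apply. This way of passing a singular flow through a smooth graph of one more dimension is due to S\'aez--Schn\"urer \cite{SS14}.

\subsection{Shape and growth}
The round ovals have diameter of order $\sqrt{|t|\log|t|}$, see \cite{ADS19,DH21}. The new flows are much longer.

\begin{Thm}\label{Thm_Shape}
There is a constant $c_S\in(0,\infty)$, depending only on $S$ and $\psi$, such that the flows of Theorem \ref{Thm_Intro_Ovals} satisfy
\[
|t|^{-\mu/2}M_t\longrightarrow\{0\}\times\{Q\leq c_S\}\qquad\text{as }t\to-\infty
\]
in the Hausdorff distance. Moreover, $\limsup_{t\to-\infty}|t|^{1-\mu/2}\max_{M_t}|H|>0$.
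\end{Thm}

The shape of the limiting ellipsoid is unchanged by rigid motions, time translations and parabolic dilations. Hence, for each $S$, we obtain a $(k-1)$-parameter family of geometrically distinct flows.

By Hamilton's Harnack inequality \cite{Ham95}, a closed convex ancient flow has bounded curvature as $t\to-\infty$, and so its diameter is $O(|t|)$. Without convexity no such bound holds, even if the entropy is bounded and the blow-down is smooth with multiplicity one.

\begin{Cor}\label{Cor_Growth}
For every $N\geq3$ and $q>0$ there is a smooth closed embedded ancient flow in $\RR^{N+1}$, of entropy less than $3$ and with blow-down $S\times\RR^{N-2}$ for a closed surface $S$, such that
\[
\lim_{t\to-\infty}|t|^{-q}\diam M_t=\infty,\qquad\limsup_{t\to-\infty}|t|^{-q}\max_{M_t}|H|=\infty.
\]
\end{Cor}

We do not classify the closed ancient flows with a given blow-down, and we do not treat self-shrinkers outside the class of Theorem \ref{Thm_Main}.

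\subsection{Organization of the paper}
Section \ref{Sec_Pre} fixes notation and collects the local estimates that we use. Section \ref{Sec_Approx} constructs the approximate solution. In Section \ref{Sec_Closed} we close it up, pass to the limit, and prove Theorems \ref{Thm_Main} and \ref{Thm_Intro_Ovals}. Section \ref{Sec_Shape} proves Theorem \ref{Thm_Shape} and Corollary \ref{Cor_Growth}. Appendix \ref{Sec_App} contains two standard facts about graphs over $S\times\RR^k$.

\section{Preliminaries}\label{Sec_Pre}

Unless stated otherwise, $S\subset\RR^{n+1}$ is a closed, connected, embedded, non-round self-shrinker, $k\geq1$ and $N=n+k$. We use the following notation.
\begin{itemize}
\item $(x,w)\in\RR^{n+1}\times\RR^k$ are the coordinates for a mean curvature flow, and $(x,y)$ are the coordinates for the rescaled flow.
\item $\nu$ is the outward unit normal of a closed embedded hypersurface, $H=\operatorname{div}\nu$, and $\nu_i$ is the component of $\nu$ along the $i$-th coordinate direction of $\RR^k$. The outward normal of $S$ is $\nu_S$.
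\item $\nabla$ is the connection of $S\times\RR^k$, and $B_r(y)$ is a ball in $\RR^k$.
\item A hypersurface \textbf{is the graph of $v$ over $E\subset\RR^k$} if its whole intersection with $\RR^{n+1}\times E$ equals $\{(p+v(p,y)\nu_S(p),y):p\in S,\ y\in E\}$.
\end{itemize}

\subsection{Rescaled flow and entropy}
Given a mean curvature flow $M_t$ with $t<0$, the rescaled flow is $\tM_\tau:=e^{\tau/2}M_{-e^{-\tau}}$. Thus $y=e^{\tau/2}w$. It moves with velocity $\vec H+X/2$, up to tangential terms. The \textbf{Gaussian area} of an $N$-dimensional hypersurface is $\cF[M]=(4\pi)^{-N/2}\int_Me^{-|X|^2/4}$. The \textbf{entropy} is the supremum of $\cF$ over all translations and dilations of $M$. For a self-shrinker it equals $\cF$, see \cite{CM12}.

On $S$ we have $LH=H$ and $H\not\equiv0$, see \cite{CM12}. Hence $\mu\geq1$. If $\mu=1$, then $H$ is a multiple of $\psi$, so $H>0$ and $S$ is round \cite{Hui90,CM12}. Therefore $\mu>1$.

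Set
\[
\cD:=\partial_\tau+\tfrac12\,y\cdot\nabla_y,
\]
which is the $\tau$-derivative at fixed $w$. There is $\delta=\delta(S,k)>0$ such that graphs with $|v|+|\nabla v|\leq\delta$ move by the rescaled flow if and only if
\begin{equation}\label{Eq_Graph}
\cD v=\cG[v]:=\mathbf a(p,v,\nabla v):\nabla^2v+\mathbf b(p,v,\nabla v).
\end{equation}
Here $\mathbf a$ and $\mathbf b$ are smooth and independent of $y$ and $\tau$, and $\mathbf a$ is positive definite. Moreover $\cG[0]=0$, the linearization of $\cG$ at $0$ is $L+\Delta_y$, and $\cG$ commutes with isometries of $\RR^k$. See Appendix \ref{Sec_App}. Equation \eqref{Eq_Graph} is invariant under the substitution $y\mapsto y+e^{\tau/2}w_0$. Interior estimates for it therefore hold uniformly on neighborhoods that move along the curves $w=\text{const}$.

Fix a small $h_0>0$ and a smooth function $f$ on $\RR^{n+1}$, constant outside a compact set, such that
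\[
f(p-h\psi(p)\nu_S(p))=h\qquad\text{for }p\in S,\ |h|\leq h_0,
\]
with $f>h_0$ on the rest of $\Omega$ and $f<-h_0$ on the rest of $\RR^{n+1}\setminus\Omega$. We decrease $\delta$ so that $\delta<h_0\min\psi$. Then $f=-v/\psi$ on the graph of $v$. The hypersurface $S_h:=\{f=h\}$ is the graph of $-h\psi$, and
\begin{equation}\label{Eq_Sh}
\cG[-h\psi]=-\mu h\psi+O(h^2).
\end{equation}
In particular, $H-\frac12\langle x,\nu\rangle>0$ on $S_h$ for small $h>0$.

\subsection{Local estimates}
We use two known estimates for smooth closed embedded flows in $\RR^{N+1}$. The balls in them are balls of $\RR^{N+1}$.

\emph{Curvature estimate for graphs} (\cite[Section 3]{EH91}, \cite[Chapter 3]{Eck04}). Suppose that $\langle\nu,e\rangle\geq\theta>0$ in a ball of radius $r$ during a time interval of length $r^2$, for some fixed unit vector $e$. Then $|\nabla^\ell A|\leq C(N,\ell,\theta)r^{-1-\ell}$ in the concentric ball of radius $r/2$ during the last quarter of the interval.

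\emph{Pseudolocality} (\cite[Theorem 7.5]{CY07}). There is $\epsilon_N>0$ with the following property. Suppose that in a ball of radius $r$ centered on the initial hypersurface, that hypersurface is a graph with $|A|\leq r^{-1}$. Then $|A|\leq(\epsilon_Nr)^{-1}$ in the concentric ball of radius $\epsilon_Nr$ for a time $(\epsilon_Nr)^2$, as long as the flow exists.

The following consequence of pseudolocality is proved in Appendix \ref{Sec_App}.

\begin{Lem}\label{Lem_Short}
There are $s,\eta\in(0,1)$ and $\Lambda<\infty$, depending only on $S$, $k$ and $\delta$, with the following property. Let $\tM_\tau$ be a smooth closed embedded rescaled flow, and suppose that $\tM_{\tau_1}$ is a graph over $B_2(y_1)$ with $C^2$ norm at most $\eta$. Then for $\tau\in[\tau_1,\tau_1+2s]$, as long as the flow exists, $\tM_\tau$ is a graph over $B_1(e^{(\tau-\tau_1)/2}y_1)$ with
\begin{equation}\label{Eq_G}
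|v|+|\nabla v|\leq\delta,\qquad|\nabla^2v|\leq\Lambda.
\end{equation}
\end{Lem}

\subsection{Level set flow}
This is needed only in Section \ref{Sec_Shape}. For bounded Lipschitz initial data, the level set equation $u_t=|Du|\operatorname{div}(Du/|Du|)$ has a unique bounded viscosity solution \cite{CGG91,ES91,GGIS91}. If the initial data are uniformly bounded, uniformly Lipschitz and converge locally uniformly, then the solutions converge locally uniformly. The set $\{u(\cdot,t)\geq h\}$ depends only on the initial set $\{u\geq h\}$, and is called its \textbf{level set flow}. This flow preserves inclusions, is a semigroup, and obeys comparison with smooth sub- and supersolutions. The region enclosed by a smooth closed flow moves by level set flow.

\section{Approximate Solutions near the Cylinder}\label{Sec_Approx}

Fix $Q$ as in Theorem \ref{Thm_Intro_Ovals}. For $\tau\leq0$ and an integer $K\geq6$, to be chosen later, put
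\[
\kappa:=\frac{\mu-1}2>0,\qquad\sigma:=e^{\kappa\tau},\qquad z:=\sigma y=|t|^{-\mu/2}w,\qquad\rho:=\big(K^2\sigma^2+|z|^2\big)^{1/2}.
\]
Then
\begin{equation}\label{Eq_Rules}
\cD z=\tfrac\mu2z,\qquad\cD\sigma=\kappa\sigma,\qquad\cD\rho\geq\kappa\rho,\qquad|\nabla_y\rho|\leq\sigma.
\end{equation}
Let $\cA:=\cD-L-\Delta_y$. Since $2\kappa=\mu-1$, the function
\[
V_2:=-\Big(Q(z)-2\sigma^2\sum_ia_i\Big)\psi
\]
satisfies $\cA V_2=0$. The goal of this section is to correct $V_2$ to high order.

\begin{Prop}\label{Prop_Approx}
There are a smooth function $V(p,y,\tau)$, even in each $y_i$, and constants $\rho_0,C>0$, depending on $S$, $Q$ and $K$, such that on $\{\rho\leq\rho_0\}$ we have
\begin{gather}
|V|+|\nabla V|+|\nabla^2V|\leq C\rho^2,\qquad|\cD V-\cG[V]|\leq C\rho^{K+1},\label{Eq_V1}\\
|V-V_2|\leq C\rho^3,\qquad|\partial_{y_i}(V-V_2)|\leq C\sigma^2|y_i|\rho^{3/2}.\label{Eq_V2}
\end{gather}
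Moreover, $V\to0$ smoothly on bounded sets as $\tau\to-\infty$.
\end{Prop}

Let $\cP_d$ be the space of finite sums of terms
\[
\phi(p)\,\tau^l\sigma^mz^\alpha,\qquad\phi\in C^\infty(S),\quad m+|\alpha|=d,\quad l=0\text{ whenever }m=0.
\]
We use the same symbol when $\phi$ is a tensor. Then $\cP_d\cdot\cP_{d'}\subset\cP_{d+d'}$. The operators $\nabla_S$, $\nabla_y=\sigma\nabla_z$ and $\cD$ preserve $\cP_d$. For $m\geq1$ we have $|\tau|^l\sigma^m\leq C\sigma^{m-1/2}$. Hence each $P\in\cP_d$ satisfies
\begin{equation}\label{Eq_Size}
|P|\leq C(P)\,\rho^{d-1/2}\qquad\text{on }\{\rho\leq1\}.
\end{equation}

\begin{Lem}\label{Lem_Solve}
For $d>2$, the map $\cA:\cP_d\to\cP_d$ is surjective.
\end{Lem}

\begin{proof}
Let $\phi(p,\tau)$ be a polynomial in $\tau$ with coefficients in $C^\infty(S)$, and let $c:=|\alpha|\mu/2+m\kappa$. By \eqref{Eq_Rules},
\[
\cA(\phi\,\sigma^mz^\alpha)=\big((\partial_\tau+c-L)\phi\big)\sigma^mz^\alpha-\phi\,\sigma^{m+2}\Delta_zz^\alpha.
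\]
The last term lies in $\cP_d$ and has lower degree in $z$. By induction on $|\alpha|$, it suffices to solve $(\partial_\tau+c-L)\phi=\phi'$ in the appropriate class.

If $m=0$, then $\phi'$ is independent of $\tau$ and $c=d\mu/2>\mu$. So $c-L$ is invertible, and there is a solution independent of $\tau$. If $m\geq1$, we split $\phi'$ orthogonally in the Gaussian $L^2$ space of $S$. On $\ker(c-L)$ we integrate in $\tau$. On its complement we apply $\sum_{l\geq0}(-\partial_\tau)^l(c-L)^{-l-1}$, which is a finite sum on polynomials.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_Approx}]
By Taylor's theorem,
\[
\cG[v]=(L+\Delta_y)v+\sum_{q=2}^K\cG_q[v]+O\big((|v|+|\nabla v|+|\nabla^2v|)^{K+1}\big),
\]
where $\cG_q$ is a homogeneous polynomial of degree $q$ in $(v,\nabla v,\nabla^2v)$, with coefficients that depend smoothly on $p$ alone. We look for $V=V_2+V_4+\dots+V_{2K}$ with $V_{2d}\in\cP_{2d}$.

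Expand $\sum_q\cG_q[V]$ and group the terms by the space $\cP_{2d}$ in which they lie. The group in $\cP_{2d}$ involves only $V_2,\dots,V_{2d-2}$. For $d=2,\dots,K$ in turn, Lemma \ref{Lem_Solve} gives $V_{2d}$ such that $\cA V_{2d}$ equals this group. Averaging over the reflections $y_i\mapsto-y_i$ at each step, we may take $V_{2d}$ even in each $y_i$.

Now $\cD V-\cG[V]$ is the sum of the Taylor remainder and finitely many elements of spaces $\cP_d$ with $d\geq2K+2$. So \eqref{Eq_V1} and the first bound in \eqref{Eq_V2} follow from \eqref{Eq_Size}. By evenness, $\partial_{y_i}V_{2d}\in\sigma^2y_i\,\cP_{2d-2}$, which gives the second bound in \eqref{Eq_V2}. The last assertion is clear from the form of $V$.
\end{proof}

The next lemma provides the barrier. The point is that $K$ can be as large as we like.

\begin{Lem}\label{Lem_Barrier}
There is $C_0=C_0(S,k)$ such that the following holds if $K\kappa\geq C_0+1$ and $\eps>0$ is small, depending on $K$ and $V$. Let $v$ solve \eqref{Eq_Graph} on $\{\rho\leq\eps,\ \tau_1\leq\tau\leq\tau_2\}$, with $|v|+|\nabla v|\leq\delta$ and $v=V$ at $\tau=\tau_1$. Then
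\[
|v-V|\leq2\delta\,(\rho/\eps)^K.
\]
\end{Lem}

\begin{proof}
For small $\eps$, the $C^2$ norm of $V$ on $\{\rho\leq\eps\}$ is at most $\delta$. By \eqref{Eq_Graph} and \eqref{Eq_V1},
\[
|\mathcal L(v-V)|\leq C\rho^{K+1},\qquad\mathcal L:=\cD-\mathbf a(p,v,\nabla v):\nabla^2-\mathbf b'\cdot\nabla-\mathbf c',
\]
where $\mathbf a$, $\mathbf b'$ and $\mathbf c'$ are bounded in terms of $S$ and $k$ only.

Let $\Phi:=\rho^K=\sigma^K(K^2+|y|^2)^{K/2}$. Direct differentiation gives
\[
\cD\Phi\geq K\kappa\Phi,\qquad|\nabla\Phi|\leq\Phi,\qquad\|\nabla^2\Phi\|_{\rm op}\leq\Phi.
\]
Hence $\mathcal L\Phi\geq(K\kappa-C_0)\Phi\geq\Phi$, with $C_0$ independent of $K$. If $C\eps^{K+1}\leq2\delta$, it follows that $\mathcal L(2\delta\eps^{-K}\Phi)\geq|\mathcal L(v-V)|$. On the parabolic boundary we have $|v-V|\leq2\delta\eps^{-K}\Phi$. The lemma follows from the maximum principle on this compact region.
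\end{proof}

\section{Closed Ancient Flows}\label{Sec_Closed}

The main goal of this section is the following more precise form of Theorem \ref{Thm_Intro_Ovals}.

\begin{Thm}\label{Thm_Existence}
There are $\eps,C_1,C_2>0$, $\tau_0<0$, and a smooth closed embedded rescaled flow $\{\tM_\tau\}_{\tau\leq\tau_0}$ satisfying (i)--(iii) of Theorem \ref{Thm_Intro_Ovals}, such that the following hold.
\begin{enumerate}[(a)]
\item $\tM_\tau$ is the graph of a function $v$ over $\{\rho\leq\eps\}$, with
\begin{equation}\label{Eq_Profile}
|v+Q(z)\psi|\leq C_1(\sigma^2+|z|^3).
\end{equation}
\item $|x|+Q(z)\leq C_2$ on $\tM_\tau$.
\end{enumerate}
\end{Thm}

The constants are chosen in the following order. Take $s,\eta,\Lambda$ from Lemma \ref{Lem_Short}. By interior estimates and interpolation, there is $\eta'>0$ with this property:
\begin{equation}\label{Eq_Interp}
\parbox{0.85\textwidth}{if $v$ solves \eqref{Eq_Graph} and satisfies \eqref{Eq_G} and $|v|\leq\eta'$ for $\tau\in[\tau_1-s,\tau_1]$ and $y\in B_3(e^{(\tau-\tau_1)/2}y_1)$, then $v(\cdot,\tau_1)$ has $C^2$ norm at most $\eta$ on $S\times B_2(y_1)$.}
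\end{equation}
Fix $K\geq6$ with
\begin{equation}\label{Eq_K}
K\kappa\geq C_0+1,\qquad2\delta e^{-K\kappa s/2}\leq\eta'/2.
\end{equation}
This determines $V$. Next choose $\eps>0$ small. In particular we require that Lemma \ref{Lem_Barrier} applies, and that on $\{\rho\leq5\eps\}$ we have $Q(z)<h_0$ and $\|V\|_{C^2}\leq\min\{\eta,\eta'/2,\delta/2\}$. A small constant $h>0$ will be chosen after $\eps$. Finally, $\tau_0$ is taken very negative, so that $\sigma$ is small compared with all the earlier constants. Put $t_0:=-e^{-\tau_0}$.

\subsection{The approximating flows}
Let $\tau_j<\tau_0$ tend to $-\infty$, and put $t_j:=-e^{-\tau_j}$. Let $\chi$ be a smooth cutoff function with $\chi=1$ on $[0,3]$ and $\chi=0$ on $[4,\infty)$. By \eqref{Eq_V2}, the function $U:=V+Q(z)\psi$ satisfies
\begin{equation}\label{Eq_U}
|U|\leq C(\sigma^2+|z|^3),\qquad|\partial_{y_i}U|\leq C\sigma^2|y_i|\rho^{3/2},
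\end{equation}
with $C$ independent of $\eps$. At time $\tau_j$, define a hypersurface $\tM^j_{\tau_j}$ as follows.
\begin{itemize}
\item Over $\{\rho\leq5\eps\}$ it is the graph of $v^j_0:=-Q(z)\psi+\chi(\rho/\eps)U$.
\item Over $\{\rho\geq4\eps\}$ it is the set $\{f(x)=Q(z)\}$.
\end{itemize}
The two definitions agree on the overlap, and $v_0^j=V$ on $\{\rho\leq3\eps\}$.

\begin{Lem}\label{Lem_Initial}
$\tM^j_{\tau_j}$ is a smooth closed embedded hypersurface, diffeomorphic to the rounded boundary of $\overline\Omega\times\overline{B^k}$. It is invariant under each reflection $y_i\mapsto-y_i$, and $y_i\nu_i>0$ wherever $y_i\neq0$.
\end{Lem}

\begin{proof}
The set $\{f(x)=Q(z)\}$ is compact. It is smooth, because $DQ\neq0$ for $z\neq0$ and $0$ is a regular value of $f$. A linear change of $y$ takes it to $\{f(x)=|y|^2\}$, which is the rounded boundary of $\overline\Omega\times\overline{B^k}$. Multiplying the term $\chi U$ by a parameter in $[0,1]$ gives an isotopy from this set to $\tM^j_{\tau_j}$. The symmetry is clear.

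Over $\{\rho\geq4\eps\}$, the outward normal is a positive multiple of $(-Df,\nabla_yQ(z))$, so $\nu_i$ has the sign of $y_i$. On the graphical part, $\nu_i$ is a positive multiple of $-\partial_{y_i}v_0^j$. Since $\partial_{y_i}\rho=\sigma^2y_i/\rho$, \eqref{Eq_U} gives
\[
\frac{-\partial_{y_i}v^j_0}{\sigma^2y_i}\geq2a_i\psi-C\eps^{3/2}-C\,\frac{\sigma^2+\eps^3}{\eps^2}>0
\]
by the choice of $\eps$ and $\tau_0$.
\end{proof}

Let $\tM^j_\tau$ be the smooth rescaled flow with this initial value, and let $M^j_t$ be the corresponding mean curvature flow. Let $I_j$ be the set of $\tau\in[\tau_j,\tau_0]$ at which the smooth flow exists. We shall see in Proposition \ref{Prop_Smooth} that $I_j=[\tau_j,\tau_0]$.

\subsection{The cylindrical region}

\begin{Prop}\label{Prop_Cyl}
For $\tau\in I_j$, the hypersurface $\tM^j_\tau$ is the graph over $\{\rho\leq\eps\}$ of a function $v^j$ that satisfies \eqref{Eq_G} and
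\begin{equation}\label{Eq_Close}
|v^j-V|\leq2\delta(\rho/\eps)^K.
\end{equation}
\end{Prop}

\begin{proof}
We prove the graph property and \eqref{Eq_G} by induction, in time steps of length $s$. On any initial time interval where they hold, \eqref{Eq_Close} follows from Lemma \ref{Lem_Barrier}.

Let $\rho(y,\tau)\leq\eps$ with $\tau\leq\tau_j+2s$, and put $y_1:=e^{(\tau_j-\tau)/2}y$. By \eqref{Eq_Rules}, $\rho\leq\eps+2\sigma\leq3\eps$ on $B_2(y_1)$ at time $\tau_j$. There the initial hypersurface is the graph of $V$, so Lemma \ref{Lem_Short} gives the claim near $(y,\tau)$.

Suppose that the claim holds up to a time $\tau'\geq\tau_j+2s$. Let $\tau\in I_j\cap(\tau',\tau'+s]$ and $\rho(y,\tau)\leq\eps$. Put $\tau_1:=\tau-s$ and $y_1:=e^{-s/2}y$. By \eqref{Eq_Rules}, on the moving neighborhood of $(y_1,\tau_1)$ that appears in \eqref{Eq_Interp} we have
\[
\rho\leq e^{-\kappa s}\eps+3\sigma\leq e^{-\kappa s/2}\eps.
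\]
The induction hypothesis applies there. By \eqref{Eq_Close} and \eqref{Eq_K},
\[
|v^j|\leq|V|+2\delta e^{-K\kappa s/2}\leq\eta'.
\]
By \eqref{Eq_Interp}, $v^j(\cdot,\tau_1)$ has $C^2$ norm at most $\eta$ on $S\times B_2(y_1)$. Lemma \ref{Lem_Short} now gives the claim near $(y,\tau)$.
\end{proof}

By \eqref{Eq_Close} and \eqref{Eq_U}, each $v^j$ satisfies \eqref{Eq_Profile} with $C_1$ independent of $j$ and $\tau_0$.

We also need a gradient bound from below. Put $R:=8k$. On $\{|y|\leq3R+1\}$ we have $\rho\leq C\sigma$. Interpolating between \eqref{Eq_Close} and the $C^2$ bound in \eqref{Eq_G}, we obtain $|\nabla(v^j-V)|\leq C\sigma^{K/2}\leq C\sigma^3$ on $\{|y|\leq3R\}$. Together with \eqref{Eq_V2}, this gives $c_1>0$, independent of $j$, such that
\begin{equation}\label{Eq_Tilt}
\nu_i\geq c_1\sigma^2\qquad\text{on }\tM^j_\tau\cap\{|y|\leq3R,\ y_i\geq1\},\quad\tau\in I_j.
\end{equation}

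\subsection{A uniform bound on the size}

\begin{Prop}\label{Prop_Size}
There is $C_2$, independent of $j$, such that $|x|+Q(z)\leq C_2$ on $\tM^j_\tau$ for all $\tau\in I_j$.
\end{Prop}

\begin{proof}
Choose $h>0$ so small that $H-\frac12\langle x,\nu\rangle>0$ on $S_h$, that $\{Q(z)\leq4h\}\subset\{|z|\leq\eps/2\}$, and that $C_1|z|^3\leq\frac h2\min\psi$ on this set. The proposition holds on $\{Q(z)\leq4h\}$ by Proposition \ref{Prop_Cyl}. So we work on the part of the flow where $Q(z)\geq4h$.

We first check that $f(x)\geq3h$ on its parabolic boundary. Where $Q(z)=4h$, this follows from \eqref{Eq_Profile}. At time $\tau_j$, the definition of the initial hypersurface and \eqref{Eq_U} give $f(x)\geq\frac34Q(z)\geq3h$. On the whole parabolic boundary we also have $Q(z)\leq\max f$.

Fix $c>0$ with $c\Lip(f)(\max f)^{1/(2\mu)}\leq h$. For a unit vector $\omega\in\RR^{n+1}$, define
\[
g:=c\,Q(z)^{1/(2\mu)},\qquad\varphi(x,y,\tau):=f(x-g\omega).
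\]
Then $\varphi\geq2h$ on the parabolic boundary. By \eqref{Eq_Rules}, $\cD g=g/2$. Since $g$ is homogeneous in $z$ of degree $1/\mu<1$, we have $|\nabla_yg|+|\nabla_y^2g|\leq C\sigma$ on $\{Q(z)\geq4h\}$.

\medskip
\noindent\textbf{Claim.} $\varphi>h$ on $\tM^j_\tau\cap\{Q(z)\geq4h\}$.
\medskip

Otherwise $\varphi$ reaches the value $h$ for the first time at an interior point $X=(x,y)$. At this point $T:=T_X\tM^j_\tau=(D\varphi)^\perp$, and the parabolic minimum principle along the flow gives
\[
\partial_\tau\varphi+\tfrac12\langle X,D\varphi\rangle-\tr_TD^2\varphi\leq0.
\]
Let $x':=x-g\omega\in S_h$. Since $\cD g=g/2$, the first two terms add up to $\frac12\langle x',Df(x')\rangle$. The derivative bounds for $g$ give
\[
\tr_TD^2\varphi=\tr_{T_{x'}S_h}D^2f+O(\sigma)=-|Df|\,H_{S_h}+O(\sigma).
\]
The outward normal of $S_h$ is $-Df/|Df|$. We conclude that
\[
|Df|\Big(H_{S_h}-\tfrac12\langle x',\nu\rangle\Big)\leq C\sigma.
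\]
The left side has a positive lower bound on $S_h$, so this is impossible for $\tau\leq\tau_0$. The claim is proved.

By the claim, both $x+g\omega$ and $x-g\omega$ lie in $\Omega$. Hence $2g\leq\diam\Omega$ and $x$ is bounded. This proves the proposition.
\end{proof}

\subsection{Regularity at the tips}
Along any mean curvature flow,
\begin{equation}\label{Eq_Jacobi}
(\partial_t-\Delta)\nu_i=|A|^2\nu_i.
\end{equation}
The flow $M^j_t$ keeps its reflection symmetries, so $\nu_i=0$ on $\{w_i=0\}$. By Lemma \ref{Lem_Initial} and the maximum principle,
\begin{equation}\label{Eq_Sign}
\nu_i\geq0\qquad\text{on }M^j_t\cap\{w_i\geq0\}.
\end{equation}
We now make this bound quantitative, as in the gradient estimate of \cite{EH91}.

\begin{Lem}\label{Lem_Tilt}
Let $t_1\in[t_j,t_0)$ be a time at which $M^j$ exists, and let $r:=\sqrt{8k|t_1|}$. Suppose that $\overline{B_r(\bar w)}\subset\{w_i>0\}$, and that $\nu_i\geq\theta>0$ on $M^j_{t_1}\cap\{|w-\bar w|\leq r\}$. Then $\nu_i\geq\theta/2$ on $M^j_t\cap\{|w-\bar w|\leq r/2\}$ for $t\in[t_1,t_0]$, as long as the flow exists.
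\end{Lem}

\begin{proof}
Let $\beta:=1-r^{-2}\big(|w-\bar w|^2+2k(t-t_1)\big)$. The coordinate functions solve the heat equation along the flow, so
\[
(\partial_t-\Delta)|w-\bar w|^2=-2\sum_l|\nabla w_l|^2\geq-2k.
\]
Thus $(\partial_t-\Delta)\beta\leq0$. By \eqref{Eq_Jacobi} and \eqref{Eq_Sign}, $\nu_i-\theta\beta$ is a supersolution of the heat equation on $\{\beta>0\}$. It is nonnegative at time $t_1$ by assumption, and on $\{\beta=0\}$ by \eqref{Eq_Sign}. Hence $\nu_i\geq\theta\beta$ there. Finally, $\beta\geq1/2$ when $|w-\bar w|\leq r/2$ and $t\leq0$.
\end{proof}

\begin{Prop}\label{Prop_Smooth}
The flow $M^j_t$ is smooth on $[t_j,t_0]$. A subsequence converges smoothly, with multiplicity one and uniformly on compact time intervals, to a closed embedded flow $\{M_t\}_{t\leq t_0}$.
\end{Prop}

\begin{proof}
Consider a point $(\bar x,\bar w,\bar t)$ with $t_j<\bar t\leq t_0$, and suppose that the flow is smooth before time $\bar t$. If $|\bar w|<3R\sqrt{|\bar t|}$, then Proposition \ref{Prop_Cyl} bounds the curvature near this point, independently of $j$.

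Suppose instead that $|\bar w|\geq3R\sqrt{|\bar t|}$. After a reflection, $\bar w_i\geq|\bar w|/\sqrt k$ for some $i$. Let
\[
t_1:=\max\{t_j,\,-|\bar w|^2/R^2\}<\bar t,\qquad r:=\sqrt{8k|t_1|}.
\]
Since $|\bar w|\geq R\sqrt{|t_1|}$ and $R=8k$, we have $w_i\geq(8\sqrt k-\sqrt{8k})\sqrt{|t_1|}\geq\sqrt{|t_1|}$ on $\overline{B_r(\bar w)}$. We check the hypothesis of Lemma \ref{Lem_Tilt}.
\begin{itemize}
\item If $t_1=t_j$, it holds for some $\theta>0$ by Lemma \ref{Lem_Initial} and compactness.
\item If $t_1>t_j$, the rescaled ball lies in $\{|y|\leq2R,\ y_i\geq1\}$. So it holds with $\theta=c_1|t_1|^{-2\kappa}$ by \eqref{Eq_Tilt}.
\end{itemize}
In both cases $\nu_i\geq\theta/2$ in a backward parabolic neighborhood of $(\bar x,\bar w,\bar t)$. The curvature estimate for graphs then bounds all derivatives of $A$ near this point. The flow stays in a compact set, so it cannot become singular at time $\bar t$. This proves the first assertion.

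Now fix a compact time interval in $(-\infty,t_0]$. By Proposition \ref{Prop_Size}, on this interval all the flows lie in one compact set. For each point of that set, the case $t_1=t_j$ does not occur once $j$ is large. So the bounds above are independent of $j$, and by interior estimates so are the bounds on all derivatives of $A$.

It remains to exclude multiplicity. Over $\{|y|<3R\}$ each $\tM^j_\tau$ is a single graph. Near any other point, $\nu_i\geq\theta/2$. So a short segment in the direction of $w_i$ can cross $M^j_t$ only from the inside to the outside, and therefore at most once. Thus $M^j_t$ is locally a single graph with uniform estimates. The second assertion follows from the Arzel\`a--Ascoli theorem and a diagonal argument.
\end{proof}

\subsection{Proofs of the existence theorems}

\begin{proof}[Proof of Theorems \ref{Thm_Existence} and \ref{Thm_Intro_Ovals}]
Let $M_t$ be the limit in Proposition \ref{Prop_Smooth}. Statements (a) and (b) pass to the limit from Propositions \ref{Prop_Cyl} and \ref{Prop_Size}. Property (i) follows from Lemma \ref{Lem_Initial} and the smooth convergence.

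The bounds \eqref{Eq_G} and \eqref{Eq_Close} also pass to the limit. With \eqref{Eq_V2}, they give $v=V_2+O(\sigma^3)$ on bounded sets. By interior estimates, $v\to0$ smoothly on bounded sets as $\tau\to-\infty$. Since $\sigma^2=|t|^{1-\mu}$, this is (ii).

To prove (iii), fix $t$, a center and a scale. By Huisken's monotonicity formula \cite{Hui90}, the corresponding Gaussian integral over $M^j_t$ is at most $\cF[b_j\tM^j_{\tau_j}+X_j]$, where $b_j\to1$ and $X_j\to0$. Over $\{\rho\leq5\eps\}$, the hypersurface $\tM^j_{\tau_j}$ is a graph with bounded gradient that converges locally smoothly to $S\times\RR^k$. The remaining part is obtained from a subset of a fixed compact hypersurface by stretching $\RR^k$ by the factor $\sigma^{-1}$. It has area at most $C\sigma^{-k}$ and lies at distance at least $\eps\sigma^{-1}$ from the origin, so its contribution tends to zero. Hence $\cF[b_j\tM^j_{\tau_j}+X_j]\to\cF[S\times\RR^k]=\cF[S]$, which proves (iii).
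\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Main}]
Let $S$ be closed. If $k=0$, take $M_t=\sqrt{-t}\,S$. If $k\geq1$ and $S$ is round, take the ancient oval of \cite{Whi03,HH16}. In all other cases, apply Theorem \ref{Thm_Intro_Ovals}.

Now let $S$ be noncompact and asymptotically conical. Suppose that a closed embedded flow $\{M_t\}_{t\leq t_0}$, with $t_0<0$, has blow-down $\Sigma=S\times\RR^k$. Far out along an end, $\Sigma$ is close to a hyperplane on arbitrarily large balls. So there are two closed balls of radius $\sqrt{2N}$, disjoint from $\Sigma$ and with centers $X_\pm\neq0$, such that the segment from $X_-$ to $X_+$ meets $\Sigma$ exactly once and transversally.

For very negative $t$, the same is true with $|t|^{-1/2}M_t$ in place of $\Sigma$. So one of the two balls, dilated by $\sqrt{|t|}$, lies in the region enclosed by $M_t$. Its boundary flows to its center at time $0$. By the avoidance principle, one of the points $\sqrt{|t|}X_\pm$ lies in the region enclosed by $M_{t_0}$. That region is bounded, and we get a contradiction as $t\to-\infty$.
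\end{proof}

\section{Shape and Growth}\label{Sec_Shape}

We begin by identifying the constant $c_S$. Let $u$ solve the level set equation on $\RR^{n+1}\times[-1,\infty)$ with $u(\cdot,-1)=f$. For $0<h<h_0$, define the \textbf{rescaled extinction time}
\[
T(h):=\sup\{\tau\geq0:\ \{u(\cdot,-e^{-\tau})\geq h\}\neq\emptyset\}.
\]
This time is finite. Indeed, let $d>0$ be less than the distance from $\{f\geq h\}$ to $S$. Comparison with translates of $\sqrt{-t}\,\overline\Omega$ shows that $\sqrt{-t}\,\overline\Omega$ contains the ball of radius $d$ about each point of $\{u(\cdot,t)\geq h\}$. This is impossible for $t$ close to $0$.

\begin{Lem}\label{Lem_cS}
The limit $c_S:=\lim_{h\to0^+}he^{\mu T(h)}$ exists and lies in $(0,\infty)$.
\end{Lem}

\begin{proof}
Let $h_\pm(\tau)$ solve $h_\pm'=\mu h_\pm\pm Ch_\pm^2$ with $h_\pm(0)=h$, where $C$ is large. By \eqref{Eq_Sh}, as long as $h_\pm$ are small, $S_{h_+}$ moves inward faster than the rescaled flow, and $S_{h_-}$ moves inward more slowly. So at time $\tau$ the rescaled level set flow of $\{f\geq h\}$ contains $\{f\geq h_+(\tau)\}$ and is contained in $\{f\geq h_-(\tau)\}$. Therefore
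\[
\tau+T(h_+(\tau))\leq T(h)\leq\tau+T(h_-(\tau)).
\]
The quantities $e^{-\mu\tau}h_\pm/(\mu\pm Ch_\pm)$ are constant in $\tau$. It follows that for small $h$,
\[
\frac{he^{\mu T(h)}}{\mu+Ch}\ \text{ is nonincreasing in }h,\qquad\frac{he^{\mu T(h)}}{\mu-Ch}\ \text{ is nondecreasing in }h.
\]
The first function is positive and smaller than the second, and their ratio tends to $1$ as $h\to0$. So they have a common limit, which is positive and finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Shape}]
Let $\widetilde D_\tau$ be the closed region enclosed by $\tM_\tau$. Since this region is compact, it has the same projection to $\RR^k$ as $\tM_\tau$.

\medskip
\noindent\textbf{Claim.} Let $\tau_\ell\to-\infty$, and suppose that $z_\ell:=\sigma(\tau_\ell)y_\ell$ converges to $z_\infty$. For large $\ell$, the slice of $\widetilde D_{\tau_\ell}$ over $y_\ell$ is nonempty if $Q(z_\infty)<c_S$, and is empty if $Q(z_\infty)>c_S$.
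\medskip

Fix a small $\gamma>0$. Choose $h>0$ so small that the set $\{Q(z)\leq2h\}$ lies in $\{|z|\leq\eps/2\}$, that $C_1|z|^3\leq\frac{\gamma h}2\min\psi$ on this set, and that
\begin{equation}\label{Eq_cS}
(1-\gamma)c_S\leq h'e^{\mu T(h')}\leq(1+\gamma)c_S\qquad\text{for }0<h'\leq2h.
\end{equation}
We also take $h<c_S$. If $Q(z_\infty)\leq h$, the slice is nonempty by Theorem \ref{Thm_Existence}(a). So assume that $Q(z_\infty)>h$. Define $\vartheta_\ell\to\vartheta>0$ by $Q(z_\ell)=he^{\mu\vartheta_\ell}$.

Follow the curve $w=\text{const}$ from $(y_\ell,\tau_\ell)$ back to time $\tau_\ell-\vartheta_\ell$. At that time $Q(z)=h$, by \eqref{Eq_Rules}. Translate the unrescaled flow so that this value of $w$ becomes $0$, and dilate it parabolically so that this time becomes $t=-1$. Call the enclosed regions $D^\ell_t$. We have to examine the slice of $D^\ell_t$ over $w=0$ at $t=-e^{-\vartheta_\ell}$.

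Since $\sigma\to0$, \eqref{Eq_Profile} gives radii $R_\ell\to\infty$ such that
\[
\{f\geq(1+\gamma)h\}\times B_{R_\ell}\ \subset\ D^\ell_{-1}\cap\{|w|<R_\ell\}\ \subset\ \{f\geq(1-\gamma)h\}\times B_{R_\ell}.
\]
Let $u^\pm_\ell$ solve the level set equation in $\RR^{n+1}\times\RR^k$ with
\[
u_\ell^\pm(x,w,-1)=f(x)\pm(2\sup|f|+1)\min\{1,(|w|-R_\ell+1)_+\}.
\]
Then
\[
\{u^-_\ell(\cdot,t)\geq(1+\gamma)h\}\subset D^\ell_t\subset\{u^+_\ell(\cdot,t)\geq(1-\gamma)h\}
\]
holds at $t=-1$, and hence at all later times at which $D^\ell_t$ is defined. As $\ell\to\infty$, both $u^\pm_\ell$ converge locally uniformly to $u(x,t)$. By Theorem \ref{Thm_Existence}(b), $x$ is uniformly bounded on $D^\ell_t$.

For large $\ell$, the slice is therefore empty if $\vartheta>T((1-\gamma)h)$, and nonempty if $\vartheta<T((1+2\gamma)h)$. Since $Q(z_\infty)=he^{\mu\vartheta}$, \eqref{Eq_cS} shows that the first case occurs when $Q(z_\infty)>\frac{1+\gamma}{1-\gamma}c_S$, and the second when $Q(z_\infty)<\frac{1-\gamma}{1+2\gamma}c_S$. As $\gamma$ was arbitrary, the claim is proved.

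Recall that $z=|t|^{-\mu/2}w$. By Theorem \ref{Thm_Existence}(b), $z$ is bounded on $M_t$, and $|x|\leq C_2|t|^{1/2}=o(|t|^{\mu/2})$. So the claim gives the Hausdorff convergence.

Finally, $d(t):=\max_{M_t}|w|$ is locally Lipschitz, with $|d'(t)|\leq\max_{M_t}|H|$ almost everywhere. If $\max_{M_t}|H|=o(|t|^{\mu/2-1})$, then $d(t)=o(|t|^{\mu/2})$. This contradicts the convergence just proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Growth}]
Kapouleas--McGrath \cite[Theorems A and C, and Part III]{KM23} constructed closed, connected, embedded self-shrinkers $S_g\subset\RR^3$ of arbitrarily large genus $g$ by doubling the sphere of radius $2$. They lie in a fixed ball and satisfy
\[
\cF[S_g]<2\cF[\SSp^2_2]=8/e<3.
\]
Since $|A|^2$ is at least $-2$ times the Gauss curvature, the Gauss--Bonnet theorem gives $\int_{S_g}|A|^2\geq8\pi(g-1)$. Testing the Rayleigh quotient of $L$ with the constant function, we find
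\[
\mu(S_g)\geq\frac12+\frac{\int_{S_g}|A|^2e^{-|x|^2/4}}{\int_{S_g}e^{-|x|^2/4}}\geq c\,(g-1),
\]
with $c>0$ independent of $g$. Choose $g$ with $\mu(S_g)>2q+2$, and apply Theorems \ref{Thm_Intro_Ovals} and \ref{Thm_Shape} with $k=N-2$.
\end{proof}

\appendix
\section{Graphs over the Cylinder}\label{Sec_App}

We first derive \eqref{Eq_Graph}. Let $B:=\mathrm{Id}+v\,D\nu_S$, acting on $TS$. The graph $X=(p+v\nu_S,y)$ has unit normal $\nu=\mathbf n/|\mathbf n|$, where
\[
\mathbf n=\big(\nu_S-B^{-1}\nabla_Sv,\ -\nabla_yv\big).
\]
Its normal velocity is $v_\tau/|\mathbf n|$. So the rescaled flow equation reads
\[
v_\tau+\tfrac12\,y\cdot\nabla_yv=-|\mathbf n|H+\tfrac12\big(\langle p,\nu_S\rangle+v-\langle p,B^{-1}\nabla_Sv\rangle\big).
\]
The term $-|\mathbf n|H$ is the trace of $\nabla^2v$ in the induced metric, plus a smooth function of $(p,v,\nabla v)$. Its linearization at $v=0$ is $\Delta_S+\Delta_y+|A_S|^2$. This gives all the properties stated after \eqref{Eq_Graph}.

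\begin{proof}[Proof of Lemma \ref{Lem_Short}]
After a translation and a parabolic dilation, we may assume that $y_1=0$ and $\tau_1=0$. We work with the unrescaled flow $M_t$ for $-1\leq t\leq-e^{-2s}$. Constants depend only on $S$ and $k$.

By comparison with spheres, $M_t$ lies within distance $\sqrt{4Ns}$ of $M_{-1}$. For small $\eta$, pseudolocality applies with a fixed radius at every point of the initial graph over $B_{7/4}$. Hence, for small $s$, we have $|A|\leq C$ on $M_t\cap\{|w|<3/2\}$. The interior derivative estimates of \cite{EH91} then give $|\nabla A|\leq C(t+1)^{-1/2}$ on $M_t\cap\{|w|<4/3\}$.

Follow a point of $M_t\cap\{|w|\leq5/4\}$ backward along the flow. Since $|\partial_tX|=|H|$ and $|\partial_t\nu|=|\nabla H|$, it comes from the initial graph, it moves by at most $Cs$, and its normal turns by at most $C\sqrt s$. Thus, for small $s$ and $\eta$, the nearest point projection from $M_t\cap\{|w|<5/4\}$ to $S\times B_{5/4}$ is a proper local diffeomorphism. Its number of sheets is continuous in $t$, and so equals one.

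Therefore $M_t$ is a graph over $B_{5/4}$, with $C^1$ norm at most $C(\eta+\sqrt s)$ and with bounded second derivatives. Rescaling changes the $C^1$ norm by $O(s)$. The lemma follows by taking $s$ and $\eta$ small.
\end{proof}

\end{document}
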